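# Small-time global controllability of the Cahn–Hilliard equation from any set of positive measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Cahn–Hilliard equation on $\mathbb T^d$, $d\le 3$, is globally exactly controllable to trajectories, in arbitrarily small time, by bounded controls supported in an arbitrary set of positive measure. We also prove small-time global approximate controllability, on the torus and in bounded domains, with a control that depends on the initial state only through its mass. On the torus, finitely many fixed profiles supported in an arbitrarily small ball suffice for approximate controllability. The method also applies to the signed porous medium equation $u_t=\Delta(u^3)+f$.

## 1. Introduction

Let $d\in\{1,2,3\}$. Let $\Omega$ be the flat torus $\mathbb T^d$, or a smooth bounded connected domain of $\mathbb R^d$ with the conditions $\partial_\nu u=\partial_\nu\Delta u=0$. We study
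$$u_t=\Delta(-\Delta u+u^3-u)+f,\qquad u(0)=u_0, \tag{1.1}$$
where the control $f$ vanishes outside a set $\omega\subset\Omega$.

### Previous results

Hernández-Santamaría, Majumdar and de Teresa [HMT] proved small-time global approximate controllability on $\mathbb T^d$ using $2d+1$ Fourier modes, which act on the whole torus. They also proved *local* null controllability from sets of positive measure. Concatenation gives global null controllability, but with one stage in which the control acts everywhere. Their first open problem [HMT, §6.1] asks whether that stage can use finitely many spatially localized profiles. The sequel [HMW] also uses Fourier modes.

With localized controls, the other results known to us are local, as in [Gu, BDMM], or impose growth conditions that exclude the cubic term, as in [DR2, Ka]. Superlinear dissipation is usually an obstruction. It can destroy approximate controllability [DR2]. It also prevents small-time global null controllability for semilinear heat equations [AT] and for the cubic Ginzburg–Landau equation [XZ].

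For $u_t=\Delta\phi(u)+f$, Díaz and Ramos [DR1] proved approximate controllability when $\phi$ is essentially linear at infinity, and disproved it for fast diffusion. For slow diffusion in one dimension, [CDDM] obtains global null controllability with the help of a control acting on the whole interval.

### New results

Let $H^{-1}$ be the dual of $H^1(\Omega)$. The *mass* of $u$ is $\langle u,1\rangle$. Throughout, $T>0$ is arbitrary and $\omega$ is any measurable set of positive measure.

**Theorem 1 (exact controllability).** *Let $\bar u$ be any uncontrolled solution if $\Omega=\mathbb T^d$, and any constant if $\Omega$ is a domain. For every $u_0\in H^{-1}$ there is $f\in L^\infty((0,T)\times\omega)$ such that $u(T)=\bar u(T)$. The bound on $\|f\|_\infty$ depends on $u_0$ only through its mass.*

Let $X=H^1(\Omega)$. On the torus, $X$ may be any $H^k$ with $k\ge1$.

**Theorem 2 (approximate controllability).** *Let $m_0\in\mathbb R$, $u_1\in X$ and $\varepsilon>0$.*

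*(a) There is $f\in L^\infty((0,T)\times\omega)$ such that $\|u(T)-u_1\|_X<\varepsilon$ simultaneously for all $u_0\in H^{-1}$ of mass $m_0$.*

*(b) If $u_1=0$, one can take $f=\alpha(t)\zeta(x)$, for any prescribed compactly supported $\zeta\in L^\infty(\omega)$ of nonzero mass.*

*(c) If $\Omega=\mathbb T^d$ and $\omega$ is open, one can take $f$ with values in a space $\mathscr H\subset C_c^\infty(\omega)$ that depends only on $\omega$. Its dimension is finite and depends only on $d$.*

**Theorem 3.** *Theorem 2 holds with $X=H^{-1}$ for $u_t=\Delta(u^3)+f$, with periodic or no-flux boundary conditions.*

Theorem 1 removes the nonlocalized stage from the global null controllability theorem of [HMT] for sets of positive measure. Theorem 2(c) solves their open problem. Our controls are very large and drive $u$ far outside $[-1,1]$. We do not estimate their cost, and we do not treat the logarithmic potential.

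### Idea of the proof

We use a form of Coron's return method [Co] that resembles degaussing. We shake the system with half-period $\tau\to0$ and amplitude of order $\tau^{-1/2}$, slowly switched on and then off. At this critical amplitude three things happen.

1. The solution starting from $0$ returns close to $0$ (§3).
2. On a region of size of order one, the diffusivity $3u^2$ is of order $1/\tau$, and the initial state is erased there (§§4–5).
3. When that region is a ball, the state outside it is essentially untouched (§6).

Together these realize Poincaré's balayage out of a ball as an almost instantaneous operation (§7). Sweeping mass onto successively smaller spheres then builds any target layer by layer (§8).

## 2. Preliminaries

A *ball* is an open Euclidean ball whose closure is embedded in $\Omega$. The operator $\Delta$ is the periodic or Neumann Laplacian, extended by transposition. We give $H^{-1}$ a Hilbert norm $\|\cdot\|$, with inner product $(\cdot,\cdot)$, such that $\|w\|=\|\nabla\Delta^{-1}w\|_2$ when $w$ has mass zero. Since $d\le3$, we have $L^{4/3}\subset H^{-1}$.

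Put $A(u)=u^3-\Delta u$ and $\mathcal V=L^2_tH^1_x\cap L^4_{t,x}$. We repeatedly use
$$u^3-\tilde u^3=k\,(u-\tilde u),\qquad k=u^2+u\tilde u+\tilde u^2\ge\tfrac12(u^2+\tilde u^2)\ge\tfrac14(u-\tilde u)^2. \tag{2.1}$$
If $w\in\mathcal V$ has mass zero and $w_t=\Delta\mu$ with $\mu\in\mathcal V'$, then $w\in C_tH^{-1}$ and
$$\tfrac12\tfrac{d}{dt}\|w\|^2=-\langle\mu,w\rangle. \tag{2.2}$$
The same holds with $L^4,L^{4/3}$ in place of $\mathcal V,\mathcal V'$. By monotone operator theory [Li], (1.1) has a unique solution in $\mathcal V\cap C_tH^{-1}$ for $u_0\in H^{-1}$ and bounded $f$.

**Stability.** Suppose that $u,\tilde u,g\in\mathcal V$, that $w=u-\tilde u-g$ has mass zero, and that $w_t=\Delta(A(u)-u-A(\tilde u)+\tilde u)+r$. Then (2.1), (2.2), $\|w\|_2^2\le\|w\|\|\nabla w\|_2$ and Gronwall's lemma give
$$\sup_{[0,T]}\|w\|^2\le Ce^{CT}\Big(\|w(0)\|^2+\|r\|_{L^1H^{-1}}^2+\iint|\nabla g|^2+(1+\tilde u^2+g^2)g^2\Big). \tag{2.3}$$
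Taking $g$ constant shows that, for a fixed control, the solution depends continuously on $u_0\in H^{-1}$.

**Smoothing.** Let $S_t$ be the uncontrolled flow. If $w$ is $S_tu_0$ minus its mean, then $\frac d{dt}\|w\|^2+c\|w\|^4\le C$, where $C$ depends only on a bound for the mass. Combined with standard parabolic regularity (see [Te, Ch. III, §4.2]), this shows that for $t>0$ the map $S_t$ sends all data of bounded mass into a bounded subset of each $H^k$. By interpolation, $S_t:H^{-1}\to H^k$ is continuous.

## 3. A large trajectory that returns to zero

Fix a compactly supported $\zeta\in L^\infty(\Omega)$, a time $\delta\in(0,1]$, and $a\in C_c^\infty((0,\delta);[0,1])$. Limits are taken as $\tau\to0$. Constants may depend on $\zeta$ and $a$ unless stated otherwise.

Let $\zeta_\tau$ be the mollification of $\zeta$ at scale $\tau^{1/2}$, by a kernel $\kappa\in C_c^\infty$ with $\hat\kappa(\xi)=1+O(|\xi|^4)$. It has the same mass as $\zeta$ and tends to $\zeta$ in $L^4$. Plancherel's theorem and dominated convergence give
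$$\tau^{1/2}\|\nabla\zeta_\tau\|_2\to0,\qquad \tau^{-3/2}\|\Delta^{-1}(\zeta-\zeta_\tau)\|\to0. \tag{3.1}$$
Set
$$b(t)=\tau^{-1/2}a(t)\sin(\pi t/\tau),\qquad g=b\,\zeta_\tau .$$
The *loop* $U$ is the solution, for $t\in\mathbb R$, of
$$\partial_t(U-g)=\Delta A(U),\qquad U=0\ \text{ for }t\le0.$$
By (2.2),
$$\frac d{dt}\|U-g\|^2+\int(|\nabla U|^2+U^4)\le C\tau^{-2}1_{(0,\delta)}(t).$$
Since $\|U-g\|^4\le C\int (U^4+g^4)$, it follows that $\|U(t)\|\to0$ as $t\to\infty$, and that
$$\|U-g\|^2\le \frac C\tau,\qquad\int_t^{t+\tau}\!\!\int(|\nabla U|^2+U^4)\le \frac C\tau,\qquad\int_{\mathbb R}\!\int(|\nabla U|^2+U^4)\le \frac C{\tau^2}. \tag{3.2}$$

For $n\in\mathbb Z$ put $U_n(t)=(-1)^nU(t+n\tau)$. As $A$ is odd, $U_n$ solves the same equation with
$$g_n=\tau^{-1/2}a(t+n\tau)\sin(\pi t/\tau)\zeta_\tau .$$
By (2.1) and (2.2),
$$\frac d{dt}\|U_1-g_1-U+g\|^2\le\int|\nabla(g_1-g)|^2+k(g_1-g)^2.$$
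Here $g_1-g$ is an $O(\tau^{1/2})$ multiple of $\zeta_\tau$, supported in a bounded time interval. Hence
$$\sup_t\|U_1-g_1-U+g\|\le C. \tag{3.3}$$
This says only that the loop leaves a bounded residue. The main point is that the residue tends to zero.

**Proposition 3.1.** *We have $\|U_1-U\|_{L^4(\mathbb R\times\Omega)}\to0$ and $\|U(2\delta)\|\to0$.*

*Proof.* Let $F(x)=x|x|$. With integrals over $\mathbb R\times\Omega$, define
$$\phi_n=\frac1{n^2}\iint|F(U_n)-F(U)|^2,\quad \gamma_n=\frac1{n^2}\iint|\nabla(U_n-U)|^2,\quad e_n=\frac1{n^2}\iint(U_n-U)^4 .$$
The triangle inequality and translation invariance give $\phi_n\le\phi_1$ and $\gamma_n\le\gamma_1$. We must show that $e_1\to0$.

*Step 1: comparing $e_1$ with $e_n$.* Let $J_n=n^{-2}\int_{\mathbb R}\langle A(U_n)-A(U),U_n-U\rangle\,dt$. Integrating (2.2) over $\mathbb R$ and then translating in time gives
$$n^2J_n=\int_{\mathbb R}\langle A(U_n)-A(U),g_n-g\rangle\, dt=\int_{\mathbb R}\langle A(U),2g-g_n-g_{-n}\rangle\, dt .$$
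For $n\tau\le1$, Taylor's formula gives
$$n^{-2}(2g-g_n-g_{-n})=-\tau^{3/2}\big(a''(t)+O(n\tau)\big)\sin(\pi t/\tau)\,\zeta_\tau,$$
and this vanishes for $t\notin[-1,2]$. By (3.1) and (3.2), $\int_{-1}^2|\langle A(U),\zeta_\tau\rangle|\,dt\le C\tau^{-3/2}$. Therefore $J_1\le C$ and $|J_n-J_1|\le Cn\tau$.

For real $x,y$,
$$\tfrac1{16}(x-y)^4\le(x^3-y^3)(x-y)-\tfrac34\big(F(x)-F(y)\big)^2\le\tfrac14(x-y)^4 .$$
Indeed, the middle expression equals $\frac14(x-y)^4$ if $xy\ge0$, and $\frac14(x-y)^4-3x^2y^2$ otherwise. Consequently
$$\tfrac34\phi_1+\gamma_1+\tfrac1{16}e_1\le J_1\le J_n+Cn\tau\le\tfrac34\phi_n+\gamma_n+\tfrac14e_n+Cn\tau .$$
Thus
$$\phi_1\le C,\qquad e_1\le4e_n+Cn\tau. \tag{3.4}$$

*Step 2: some $e_n$ is small.* Given reals $x_0,\dots,x_L$, let $p_i=F(x_{i+1})-F(x_i)$ and let $\bar p$ be the mean of the $p_i$. We claim that, with an absolute constant,
$$\sum_i(x_{i+1}-x_i)^4\le C\bar p^{\,2}+CL^2\sum_i(p_i-\bar p)^2. \tag{3.5}$$
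Put $\tilde x_i=F^{-1}(F(x_0)+i\bar p)$, and note that $|F(x)-F(y)|\ge\frac12|x-y|(|x|+|y|)$. This gives
$$(x_i-\tilde x_i)^4\le4|F(x_i)-F(\tilde x_i)|^2\le4L\sum_j(p_j-\bar p)^2 .$$
For $\bar p\neq0$ it also gives
$$\sum_i(\tilde x_{i+1}-\tilde x_i)^4\le16\bar p^{\,4}\sum_i\max(|\bar p|,|F(x_0)+i\bar p|)^{-2}\le C\bar p^{\,2},$$
while the left side vanishes if $\bar p=0$. This proves (3.5). (It is related in spirit to Mironescu's theorem on roots of Sobolev functions [Mi].)

Apply (3.5) to $x_i=U_{in}(t,x)$ and integrate. Since $\sum(p_i-\bar p)^2=\sum p_i^2-L\bar p^{\,2}$, we get
$$e_n\le C\phi_{Ln}/L+CL^2(\phi_n-\phi_{Ln}).$$
By telescoping, one of the integers $n=L^i$ with $0\le i<L^3$ satisfies $\phi_n-\phi_{Ln}\le\phi_1/L^3$. For this $n$ we have $e_n\le C/L$. By (3.4), $\limsup_{\tau\to0}e_1\le C/L$. As $L$ is arbitrary, $e_1\to0$.

*Step 3: the endpoint.* For $t>\delta$, $U$ is the $H^{-1}$ gradient flow of the even convex functional $\mathcal J(U)=\int\frac12|\nabla U|^2+\frac14U^4$. Both $\mathcal J(U)$ and $\|U\|$ are nonincreasing. Following Bruck [Br], for $\delta<t<t_1$ we have
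$$\tfrac12\tfrac d{dt}\|U(t)+U(t_1)\|^2\le\mathcal J(-U(t_1))-\mathcal J(U(t))\le0 .$$
Hence $\|U(t)+U(t+\tau)\|\ge2\|U(t+\tau)\|\ge2\|U(2\delta)\|$ for $\delta<t<2\delta-\tau$. It follows that $(\delta-\tau)\|U(2\delta)\|^4\le Ce_1\to0$. ∎

## 4. The profile of the loop

Let $Q=(0,1)\times\Omega$. Let $\mathcal X$ be the space of distributions $\sigma=c+\Delta h$, with $c\in\mathbb R$ and $h\in L^{4/3}$, normed by $|c|+\inf\|h\|_{4/3}$. It is the dual of the domain of $\Delta$ in $L^4$, a reflexive space that embeds in $C^1(\bar\Omega)$. Thus $C_c^\infty(\Omega)$ is dense in $\mathcal X$. Also, probability densities whose supports shrink to $x_0$ converge in $\mathcal X$ to the Dirac mass $\delta_{x_0}$.

A *profile* with source $\sigma$ is a function $V(s,x)$ on $\mathbb R\times\Omega$, lying in $L^4(Q)$, such that
$$\partial_s\big(V-\sin(\pi s)\sigma\big)=\Delta(V^3),\qquad V(s+1)=-V(s).$$
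Anti-periodic solutions of odd monotone equations are classical; see [Ha].

**Lemma 4.1.** *Each $\sigma=c+\Delta h\in\mathcal X$ has a unique profile $V[\sigma]$. The map $\sigma\mapsto V[\sigma]\in L^4(Q)$ is uniformly continuous on bounded sets, and*
$$\|V[\sigma]-c\sin(\pi s)\|_{L^4(Q)}\le C\|h\|_{4/3}^{1/3}. \tag{4.1}$$
*Moreover, the functions $v_n(s)=\tau^{1/2}U_n(\tau s)$ satisfy*
$$\sup_{n\in\mathbb Z}\iint_Q\big|v_n-V[a(n\tau)\zeta]\big|^4+\tau|\nabla v_n|^2\longrightarrow0. \tag{4.2}$$

*Proof.* The mass of $V-c\sin(\pi s)$ is constant and anti-periodic, hence zero. For two profiles, (2.2) and anti-periodicity give
$$\iint_Q\big(V^3-\tilde V^3+\pi\cos(\pi s)(h-\tilde h)\big)\big(V-\tilde V-(c-\tilde c)\sin(\pi s)\big)=0 .$$
With (2.1) and Hölder's inequality, this gives uniqueness. It gives (4.1) on taking $\tilde V=c\sin(\pi s)$, and then uniform continuity on bounded sets.

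Now take any sequence $\tau\to0$ and any integers $n=n_\tau$. Write $v=v_n$, $\gamma(s)=\tau^{1/2}g_n(\tau s)$ and $p=v-\gamma$, so that $p_s=\Delta(v^3-\tau\Delta v)$. By (3.2) and (3.3),
$$\|p\|\le C,\qquad\iint_Qv^4+\tau|\nabla v|^2\le C,\qquad\|p(1)+p(0)\|\le C\tau^{1/2}.$$
Pass to a subsequence along which $a(n\tau)\to a_*$, $v\rightharpoonup V$ in $L^4(Q)$, $v^3\rightharpoonup\Xi$ in $L^{4/3}(Q)$, and $\|v\|_{L^4(Q)}\to\nu$. Then $\gamma\to\gamma_*=a_*\sin(\pi s)\zeta$ in $L^4(Q)$.

The limit $p_*=V-\gamma_*$ satisfies $\partial_sp_*=\Delta\Xi$ and $p_*(1)=-p_*(0)$. Hence $\iint_Q\Xi p_*=0$. The energy identity for $p$ and (3.1) now give
$$\nu^4+\lim\tau\iint_Q|\nabla v|^2=\iint_Q\Xi\gamma_*=\iint_Q\Xi V\le\nu^3\|V\|_{L^4(Q)}\le\nu^4 .$$
So the gradient term tends to zero, $v\to V$ strongly, and $\Xi=V^3$. Thus $V$ extends to a profile with source $a_*\zeta$.

This proves existence for bounded compactly supported sources, and by density for all sources. Together with uniqueness and continuity, it also proves (4.2). ∎

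The *melted set* of $\sigma$ is
$$D[\sigma]=\Big\{x:\int_0^1V[\sigma](s,x)^2\,ds>0\Big\}.$$
By continuity of the profile,
$$|D[\sigma]\setminus D[\sigma_j]|\to0\quad\text{if }\sigma_j\to\sigma\text{ in }\mathcal X. \tag{4.3}$$

## 5. The loop erases the state on the melted set

Let $u$ solve (1.1) on $[0,2\delta]$ with $f=b'(t)\zeta$. Put $y=u-U$. Then $y(0)=u(0)$ and
$$y_t=\Delta\mu,\qquad\mu=A(u)-A(U)-u+b'\Delta^{-1}(\zeta-\zeta_\tau). \tag{5.1}$$
By (3.1), the last term tends to zero in $H^{-1}$, uniformly in time. Write $N(v)=1+\|v\|_{H^1}^2+\|v\|_4^4$.

**Lemma 5.1.** *There are $c,C>0$, depending only on $\Omega$, with the following property. For $\tau\le\tau_0(\zeta,a)$, every $u(0)$, and every $v\in H^1$ with the mass of $u(0)$, the function $w=y-v$ satisfies*
$$\frac d{dt}\|w\|^2+c\int\big(|\nabla w|^2+w^4+U^2w^2\big)\le CN(v)+C\int U^2v^2. \tag{5.2}$$

*Proof.* Let $\tilde U=U+v$, so that $w=u-\tilde U$. Apply (2.2). By (2.1),
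$$\langle A(u)-A(\tilde U),w\rangle\ge\int|\nabla w|^2+\tfrac12(u^2+\tilde U^2)w^2,$$
and the right side also controls $\int w^4$. The other terms of $\langle\mu,w\rangle$ are bounded by
$$\int\Big(|\nabla v||\nabla w|+C(\tilde U^2|v|+|v|^3)|w|+|uw|\Big)+o(1)\|\nabla w\|_2 .$$
Now use Young's inequality, together with $\tilde U^2v^2\le2U^2v^2+2v^4$ and $U^2w^2\le2\tilde U^2w^2+v^4+w^4$. ∎

**Lemma 5.2.** *Fix $v\in H^1$ such that $Uv\to0$ in $L^2((0,2\delta)\times\Omega)$. Let $u(0)$ have the mass of $v$; it may vary with $\tau$ in a bounded subset of $H^{-1}$. Then, on $(0,2\delta)$,*
$$\limsup\big(\|y\|_{\mathcal V}+\|Uy\|_{L^2}\big)\le K,$$
*where $K$ depends only on $\Omega$, $v$ and that bounded set. If $a=a_*$ near a compact interval $I\subset(0,\delta)$, then for every measurable $B\subset\Omega$,*
$$\limsup\int_I\|1_By\|\,dt\le C_\Omega K\,|B\setminus D[a_*\zeta]|^{1/4}.$$

*Proof.* The first claim follows from (5.2). Since $\|U^2y\|_{L^{4/3}}\le\|U\|_{L^4}\|Uy\|_{L^2}$, it implies $\|\mu\|_{L^1H^{-1}}\le C\tau^{-1/2}$ in (5.1).

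Let $V=V[a_*\zeta]$ and $D=D[a_*\zeta]$. The function $\beta=\min(1,|V|)$ is $1$-periodic in $s$. On a neighbourhood of $I$, (4.2) gives
$$\|\beta(t/\tau)y\|_{L^2}\le\tau^{1/2}\|Uy\|_{L^2}+\|V(t/\tau)-\tau^{1/2}U\|_{L^4}\|y\|_{L^4}\to0. \tag{5.3}$$

Next, for any $1$-periodic $\Psi\in L^{4/3}(Q)$,
$$\sup_{0\le r\le\tau}\int_I\Big|\int\Psi\Big(\frac{t+r}\tau,x\Big)\big(y(t+r)-y(t)\big)dx\Big|\,dt\to0. \tag{5.4}$$
For smooth $\Psi$ with compact support in $x$, the left side is at most $C\tau\|\mu\|_{L^1H^{-1}}\le C\tau^{1/2}$. The general case follows by density, since $y$ is bounded in $L^4$.

Take $\Psi=\beta\psi$ with $\psi\in L^\infty(\Omega)$. Combine (5.3) with (5.4), and average over $r\in[0,\tau]$. With $\bar\beta=\int_0^1\beta\,ds$, we obtain
$$\int_I\Big|\int\bar\beta\psi\,y\,dx\Big|\,dt\to0 .$$
The functions $\bar\beta\psi$ are dense in $L^{4/3}(D)$, and the unit ball of $H^1$ is compact in $L^{4/3}$. Therefore $\int_I\|1_{B\cap D}\,y\|\,dt\to0$. Finally, $\|1_{B\setminus D}\,y\|\le C_\Omega|B\setminus D|^{1/4}\|y\|_4$. ∎

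**Proposition 5.3.** *Let $\zeta$ have nonzero mass. For all $T,\varepsilon>0$ and $m_0\in\mathbb R$ there is a bounded $\alpha$ such that $f=\alpha(t)\zeta$ gives $\|u(T)\|\le\varepsilon$ for every $u_0$ of mass $m_0$.*

*Proof.* Choose $\delta\le\min(1,T/6)$ with $2C\delta\le\varepsilon^2/16$, where $C$ is the constant in (5.2). Use the control on $[0,T/3]$ to make the mass zero. Switch it off until time $T-2\delta$. All the resulting states lie in one bounded set. Restart the clock there.

Use the loop built on $\lambda\zeta$, with $a=1$ near an interval $I$. By (4.1), $|\Omega\setminus D[\lambda\zeta]|\le C\lambda^{-8/3}$. Apply Lemma 5.2 with $v=0$ and $B=\Omega$, taking first $\lambda$ large and then $\tau$ small. Every solution then has a time $t\in I$ with $\|y(t)\|\le\varepsilon/4$.

By (5.2), $\|y(2\delta)\|\le\varepsilon/2$. By Proposition 3.1, $\|U(2\delta)\|\le\varepsilon/2$ for small $\tau$. ∎

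## 6. The loop has a sharp front

To reach targets other than zero, we need loops that act on a ball and nowhere else. The next lemma uses a local energy method in the spirit of [ADS]. Balls in this section are centred at $0$.

**Lemma 6.1.** *Let $B_{r_1}\Subset B_{r_2}$ be balls. There is $\eta=\eta(d,r_2-r_1)>0$ with the following property. If $\zeta$ has compact support in $B_{r_1}$ and*
$$\sup_{0\le a_*\le1}\int_0^1\!\!\int_{\Omega\setminus B_{r_1}}V[a_*\zeta]^4<\eta, \tag{6.1}$$
*then, for any $\delta$ and $a$, $U\to0$ in $L^4\big((0,2)\times(\Omega\setminus B_{r_2})\big)$.*

*Proof.* We may assume that $r:=(r_2-r_1)/3\le1$ and that $\eta\le1/2$. Put
$$\mathcal E_\rho(t)=\int_{\Omega\setminus B_\rho}(|\nabla U|^2+U^4),\qquad\bar{\mathcal E}_\rho(t)=\frac1\tau\int_t^{t+\tau}\mathcal E_\rho,\qquad m_\rho=\tau^2\sup_t\bar{\mathcal E}_\rho(t).$$
By (4.2) and (6.1), $m_{r_1}\le2\eta\le1$ for small $\tau$.

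Let $Z(t)=\int_{-\infty}^tA(U)\,dt'$, so that $\Delta Z=U-g$. Set
$$Z^\pm(t)=Z(t+\tau)\pm Z(t),\qquad \xi(t)=\|\nabla Z^+\|_2^2+\|\nabla Z^+\|_4^4 .$$
We have $\Delta Z^+=U-g-U_1+g_1$. So (3.2), (3.3), Proposition 3.1 and elliptic regularity give
$$\|\nabla Z^+\|_2\le C,\qquad\|\nabla Z^-\|_2\le C\tau^{-1/2},\qquad\sup_t\int_t^{t+3}\xi\to0. \tag{6.2}$$

*Step 1: a local energy inequality.* In this step constants depend only on $d$. Let $0<h\le1$, $\rho'=\rho-3h\ge r_1$ and $\rho+2h\le r_2$. For $i=0,1,2$ put
$$\mathcal A_i=\{\rho-(i+1)h<|x|<\rho+ih\}.$$
Let $\chi\ge0$ be a cutoff at scale $h$, equal to $0$ on $B_{\rho-h}$ and to $1$ outside $B_\rho$. For small $\tau$, $g=0$ outside $B_{r_1}$. Hence, by mollification in time,
$$\tfrac12\tfrac d{dt}\int\chi|\nabla Z|^2=-\langle A(U),\chi U+\nabla\chi\cdot\nabla Z\rangle .$$
Since $|U|\le C|D^2Z|$ on $\mathcal A_0$, we get
$$\frac12\frac d{dt}\int\chi|\nabla Z|^2+\mathcal E_\rho\le C\int_{\mathcal A_0}|\nabla U|\Big(\frac{|D^2Z|}h+\frac{|\nabla Z|}{h^2}\Big)+\frac{|U|^3|\nabla Z|}h. \tag{6.3}$$

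Let $0<\theta\le1$ and $\ell=\theta h$. Let $\varrho_\ell$ be a radial mollifier supported in $B_\ell$. By the mean value property, locally
$$\psi=\varrho_\ell*\psi+K_\ell*\Delta\psi,$$
where $K_\ell$ is supported in $\bar B_\ell$, $\|K_\ell\|_1\le C\ell^2$ and $\|\nabla K_\ell\|_1\le C\ell$. Applied to $\nabla Z$, this gives
$$\|D^2Z\|_{L^2(\mathcal A_0)}\le C\ell\|\nabla U\|_{L^2(\mathcal A_1)}+C\ell^{-1}\|\nabla Z\|_{L^2(\mathcal A_1)}.$$
So the right side of (6.3) is at most
$$C\theta\,\mathcal E_{\rho'}+C\theta^{-3}h^{-4}\int_{\mathcal A_1}(|\nabla Z|^2+|\nabla Z|^4).$$

Now $2Z=Z^+-Z^-$. On $\mathcal A_1$, the same representation gives
$$\nabla Z^-=\nabla K_\ell*\big(U(t+\tau)-U(t)\big)+\int_t^{t+\tau}\nabla\varrho_\ell*(U^3-\Delta U)\,dt'.$$
We use Young's convolution inequality. In the terms linear in $U$, we put one derivative on $U$ for the $L^2$ norm and none for the $L^4$ norm. We measure $U^3$ in $L^{4/3}(\mathcal A_2)$. The result is
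$$\int_{\mathcal A_1}(|\nabla Z^-|^2+|\nabla Z^-|^4)\le C\ell^4\big(\mathcal E_{\rho'}(t)+\mathcal E_{\rho'}(t+\tau)\big)+C\ell^{-12}\big(\tau^4\bar{\mathcal E}_{\rho'}^3+\tau^2\bar{\mathcal E}_{\rho'}^{3/2}+\tau^2\bar{\mathcal E}_{\rho'}\big).$$
The last bracket is at most $(m_{\rho'}^2+2\tau)\bar{\mathcal E}_{\rho'}$. Fixing $\theta=\theta(d)$ small, we arrive at
$$\begin{aligned}\frac12\frac d{dt}\int\chi|\nabla Z|^2+\mathcal E_\rho\le{}&2^{-102}\big(\mathcal E_{\rho'}(t)+\mathcal E_{\rho'}(t+\tau)\big)\\&+C_0h^{-16}(m_{\rho'}^2+\tau)\bar{\mathcal E}_{\rho'}+C_0h^{-4}\xi.\end{aligned} \tag{6.4}$$

*Step 2: two recursions.* Put $q=2^{-101}+C_0h^{-16}(m_{\rho'}^2+\tau)$. Integrate (6.4) over $[t,t+\tau]$ and multiply by $\tau$. The boundary term is at most $\tau\|\nabla Z^+\|_2\|\nabla Z^-\|_2$. By (6.2),
$$m_\rho\le q\,m_{\rho'}+Ch^{-4}\tau^{1/2}. \tag{6.5}$$
Integrating instead from $0$, where $Z=0$, gives
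$$\int_0^{t_1}\mathcal E_\rho\le q\int_0^{t_1+\tau}\mathcal E_{\rho'}+C_0h^{-4}\int_0^{t_1}\xi. \tag{6.6}$$

*Step 3: iteration.* Let $h_j=2^{-j}r/6$, so that $\sum_{j\ge0}3h_j=r$. Let $J$ be the largest integer with $2^J\le\tau^{-1/40}$. Choose $\eta$ with $4C_0(6/r)^{16}\eta^2\le2^{-102}$. For small $\tau$, we then have $q\le2^{-100}$ whenever $h=h_j$, $j\le J$ and $m_{\rho'}\le2\eta\,2^{-8j}$.

Set $\rho_0=r_1$ and $\rho_{j+1}=\rho_j+3h_j$. Since $2^{12J}\tau^{1/2}\to0$, (6.5) gives $m_{\rho_j}\le2\eta\,2^{-8j}$ for $j\le J$, by induction. In particular $m_{r_1+r}\le2\eta\,2^{-8J}$.

Now apply (6.6) $J$ times, starting from $t_1=2$ and $\rho=r_1+2r$, and moving inwards by $3h_0,3h_1,\dots$. All the radii exceed $r_1+r$, so $q\le2^{-100}$ at every step. By (3.2),
$$\int_0^2\mathcal E_{r_1+2r}\le C\,2^{-100J}\tau^{-2}+C\sum_j2^{-96j}\int_0^3\xi .$$
The first term is $O(\tau^{1/2})$. The second tends to zero by (6.2). ∎

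Choosing $a$ constant on an interval and using (4.2), we see that (6.1) forces $V[a_*\zeta]=0$ outside $B_{r_2}$ for all $a_*\in[0,1]$. By continuity, the same implication holds for $\mathcal X$-limits of bounded functions compactly supported in $B_{r_1}$.

**Definition.** A source $\sigma$ *melts* a ball $B$ if

- $\sigma$ has compact support in $B$;
- $V[a_*\sigma]=0$ outside $B$ for all $a_*\in[0,1]$;
- $\inf_{a_*\in[0,1]}|B\setminus D[a_*\sigma]|=0$.

**Lemma 6.2.** *(i) Every ball $B_R(x_0)$ is melted by a multiple of $\delta_{x_0}$.*

*(ii) There is $\Lambda>1$ such that every ball $B_R(x_0)$ is melted by a multiple of $\Delta\big[(R^2/\Lambda^2-|x-x_0|^2)_+\big]$.*

*Proof.* A compactly supported profile solves its equation on $\mathbb R^d$. That equation is invariant under isometries and under $(V,\sigma)\mapsto(\lambda V(s,\cdot/\lambda),\lambda\sigma(\cdot/\lambda))$. By uniqueness, it suffices to find one melted ball in each case.

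Fix balls $B_{r_1}\Subset B_{r_2}$. In case (i) let $\sigma=\epsilon\delta_0$. In case (ii) let $\sigma=\Delta\varphi$, with $\varphi=(1-|x|^2/\epsilon^2)_+$. In both cases $\sigma\to0$ in $\mathcal X$ as $\epsilon\to0$. So for small $\epsilon$ and all $0<a_*\le1$, the profile $V=V[a_*\sigma]$ vanishes outside $B_{r_2}$. By uniqueness it is radial. Let $R(a_*)$ be the least radius outside which it vanishes.

*We claim that $D[a_*\sigma]=B_{R(a_*)}$ up to a null set.* Put $Z(s)=-\frac12\int_s^{s+1}V^3$. By anti-periodicity,
$$Z_s=V^3,\qquad\Delta Z=V-a_*\sin(\pi s)\sigma .$$
On $E=B_{R(a_*)}\setminus D[a_*\sigma]$, both $V$ and $Z$ vanish. Away from the singular support of $\sigma$, $Z(s)\in W^{2,4}_{\rm loc}$ for a.e. $s$. So $\nabla Z$ and $\Delta Z$ also vanish a.e. on $E$. In case (ii), $\sigma$ is a nonzero constant in $B_\epsilon$, so $E\cap B_\epsilon$ is null.

Suppose $|E|>0$. By Fubini's theorem there is a sphere of radius $r<R(a_*)$, surrounding $\operatorname{supp}\sigma$, on which $Z=\nabla Z=0$ for a.e. $s$. Then $V1_{\Omega\setminus B_r}$ is a profile with source $0$, so it vanishes. This contradicts the definition of $R(a_*)$ and proves the claim.

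Hence $\sigma$ melts $B_{R^*}$, where $R^*=\sup R(a_*)$, provided $\operatorname{supp}\sigma\subset B_{R^*}$. In case (i) this holds because $V$ has nonzero mass, so $R^*>0$.

In case (ii) we show that $R(1)>\epsilon$ for small $\epsilon$. Suppose not, and take $a_*=1$. Then $\tilde Z=Z+\sin(\pi s)\varphi$ is supported in $\bar B_\epsilon$ and $\Delta\tilde Z=V$. By scaling and (4.1),
$$\|\tilde Z\|_{L^4(Q)}\le C\epsilon^2\|V\|_{L^4(Q)}\le C\epsilon^{2+d/4}.$$
Let $W=-(\pi\cos(\pi s)\varphi)^{1/3}$, with the real cube root. Then $\tilde Z_s=V^3-W^3$ and $\|W_s\|_{L^{4/3}(Q)}\le C\epsilon^{3d/4}$. By (2.2), $\iint_Q\tilde Z_sV=0$. Therefore
$$\tfrac14\iint_Q(V-W)^4\le\iint_Q\tilde Z_s(V-W)=\iint_Q\tilde ZW_s\le C\epsilon^{d+2}.$$
On the other hand, $\int_{B_\epsilon}V\,dx=0$, while $|\int_{B_\epsilon}W\,dx|=c\,\epsilon^d|\cos\pi s|^{1/3}$. By Jensen's inequality the left side is at least $c'\epsilon^d$. This is a contradiction for small $\epsilon$. Take $\Lambda=R^*/\epsilon$. ∎

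## 7. Balayage in arbitrarily small time

Fix a subspace $\mathcal U\subset L^\infty(\Omega)$, and allow bounded controls with values in $\mathcal U$. Write $u\leadsto v$ if, for every $\varepsilon>0$, some such control of duration at most $\varepsilon$ takes $u$ to within $\varepsilon$ of $v$ in $H^{-1}$. By continuous dependence, this relation is transitive. Therefore
$$G=\{\zeta\in H^{-1}:\ u\leadsto u+c\zeta\ \text{ for all }u\in H^{-1},\ c\in\mathbb R\}$$
is a closed subspace of $H^{-1}$.

It contains $\mathcal U$. To see this, use the control $\zeta/t_1$ on $(0,t_1)$. Apply (2.3) with $\tilde u=v+(t/t_1)\zeta'$, where $v,\zeta'\in C_c^\infty$ approximate $u_0,\zeta$ and have the same masses. Then let $t_1\to0$.

Call a compactly supported function $\zeta$ *available* if $\zeta\in\mathcal U$ or $\zeta\in G\cap C^\infty$. For available $\zeta$, the state reached at time $2\delta$ with $f=b'\zeta$ can be approximated by $\mathcal U$-valued controls of duration at most $3\delta$. Only the case $\zeta\in G\cap C^\infty$ needs an argument. Replace $b$ by a uniformly close step function $\tilde b$ vanishing at both ends. By (2.3) with $g=(\tilde b-b)\zeta$, the endpoint changes little. The new trajectory consists of free motion and finitely many jumps in the direction $\zeta$. Each jump can be approximated in arbitrarily small time.

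For a ball $B$, define the *balayage* $P_Bu=u+\Delta q$, where $q\in H_0^1(B)$, extended by zero, solves $-\Delta q=u$ in $B$. The map $P_B$ is linear and preserves mass, and $P_Bu$ annihilates $H_0^1(B)$.

**Proposition 7.1.** *Suppose that $\sigma$ melts $B$ and is an $\mathcal X$-limit of available functions compactly supported in $B$. Then $u_0\leadsto P_Bu_0$ for every $u_0\in H^{-1}$.*

*Proof.* Write $B=B_R$. Let $\mathcal F$ be the set of $v\in H^1$ that vanish on $B$ and have the mass of $u_0$. Those that vanish near $\bar B$ form an $H^1$-dense subset $\mathcal F_0$.

An $H^1$ function that vanishes a.e. outside $B$ belongs to $H_0^1(B)$. So the Hahn–Banach theorem, with a small correction of the mass, shows that $P_Bu_0$ lies in the $H^{-1}$-closure of $\mathcal F_0$. Given $\varepsilon\in(0,1)$, choose $v_1\in\mathcal F_0$ with $\|v_1-P_Bu_0\|\le\varepsilon$. Then choose $\delta\le\varepsilon$ with $2C\delta N(v_1)\le\varepsilon^2$, where $C$ is the constant in (5.2).

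*Step 1: a sequence of loops.* By Lemma 4.1 and (4.3), there are available $\zeta_j\to\sigma$ and numbers $a_j^*\in[0,1]$ such that $|B\setminus D[a_j^*\zeta_j]|\to0$, and such that $\zeta_j$ satisfies the hypotheses of Lemma 6.1 with $r_1=R$ and $r_2=R+1/j$. Take $a_j=a_j^*$ near $[\delta/j,\delta/2]$. Denote the corresponding functions by $U^j,u^j,y^j$, with $u^j(0)=u_0$.

Apply Proposition 3.1, Lemma 6.1, and Lemma 5.2 with $v=v_1$. If $\tau_j$ is small enough, then:

- $\|U^j(2\delta)\|\to0$;
- the norm of $U^j$ in $L^4((0,2\delta)\times(\Omega\setminus B_{R+1/j}))$ tends to zero;
- $y^j$ is bounded in $\mathcal V$, and $\int_0^{\delta/2}\|1_By^j\|\,dt\to0$.

By (5.2), for $v\in\mathcal F_0$ and $0\le t\le t'\le2\delta$,
$$\|y^j(t')-v\|^2\le\|y^j(t)-v\|^2+C(t'-t)N(v)+o(1). \tag{7.1}$$

*Step 2: a good time.* Along a subsequence, $1_By^j(t)\to0$ for a.e. $t<\delta/2$. By Fatou's lemma, $n(t)=\liminf_jN(y^j(t))$ is integrable. Since $1/t$ is not integrable, we can choose such a $t$ with $t\,n(t)$, and hence $t$, as small as we like.

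Along a further subsequence, $y^j(t)$ converges weakly in $H^1$, and strongly in $H^{-1}$, to some $y_*\in\mathcal F$ with $N(y_*)\le n(t)$. By (7.1) and density,
$$\|y_*-v\|^2\le\|u_0-v\|^2+CtN(v)\qquad\text{for all }v\in\mathcal F. \tag{7.2}$$

*Step 3: locating $y_*$.* Let $\psi=y_*-v_1$. It has mass zero and vanishes on $B$, so $(u_0-P_Bu_0,\psi)=\int q\psi=0$. Hence $(u_0-v_1,\psi)\le\varepsilon\|\psi\|$. Take $v=v_1-\lambda\psi$ in (7.2), with $\lambda\ge1$. This gives
$$(1+2\lambda)\|\psi\|^2\le\|u_0-v_1\|^2+2\lambda\varepsilon\|\psi\|+C\lambda^4t\,\big(n(t)+N(v_1)\big).$$
Fix $\lambda$ with $\|u_0-v_1\|^2+1\le4\lambda\varepsilon^2$. Then choose $t$ in Step 2 so that the last term is at most $1$. We get $\|\psi\|\le2\varepsilon$.

Finally, (7.1) on $[t,2\delta]$ with $v=v_1$ gives $\limsup_j\|u^j(2\delta)-v_1\|^2\le5\varepsilon^2$. Since $\zeta_j$ is available, a $\mathcal U$-valued control of duration at most $3\varepsilon$ takes $u_0$ to within $4\varepsilon$ of $P_Bu_0$. ∎

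## 8. Proof of Theorem 2

### 8.1. Building a state layer by layer

For concentric balls write $P_r=P_{B_r(x_0)}$. For $z\in H^1$, let $z_r$ be the function that equals $z$ outside $B_r$ and is harmonic in $B_r$ with the same trace. Then
$$\langle P_r\zeta,z\rangle=\langle\zeta,z_r\rangle. \tag{8.1}$$

**Lemma 8.1.** *Suppose that $u\leadsto P_ru$ for all $u$ and all $0<r\le R$. Let $E$ be the closed span of $\{P_r\zeta:\zeta\in G,\ 0<r\le R\}$. If $E\supset\Delta H_0^1(B_R)$, then $E\subset G$.*

*Proof.* Let $R\ge r_1\ge\dots\ge r_n$ and $\zeta_i\in G$. Starting from $u$, apply $P_R$, add $\zeta_1$, apply $P_{r_1}$, add $\zeta_2$, apply $P_{r_2}$, and so on. Since $P_rP_{r'}=P_{r'}$ for $r\le r'$, we obtain
$$u\leadsto P_Ru+\sum_iP_{r_i}\zeta_i .$$
So $u\leadsto P_Ru+e$ for all $e\in E$. By hypothesis $u-P_Ru\in E$, and the claim follows. ∎

### 8.2. If $\mathcal U=L^\infty(\omega)$, then $G=H^{-1}$

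Let $x_0$ be a density point of $\omega$, and let $B_R(x_0)$ be any ball. The normalized indicators of $\omega\cap B_\epsilon(x_0)$ are available and converge to $\delta_{x_0}$. By Lemma 6.2(i) and Proposition 7.1, $u\leadsto P_ru$ for all $r\le R$.

Let $z\in H^1$ annihilate $E$. By (8.1), $z_r=0$ a.e. on $\omega\cap B_r$, which has positive measure. Since $z_r$ is harmonic in $B_r$, it vanishes there. So $z$ has zero trace on $\partial B_r$ for every $r\le R$, and hence $z=0$ in $B_R$.

It follows that $E$ contains $L^2(B_R)$ and $\Delta H_0^1(B_R)$. Lemma 8.1 gives $L^2(B_R(x_0))\subset G$.

We may now repeat the argument with this ball in place of $\omega$ and any of its points as centre. Smooth approximations of the Dirac mass at that point are available. Since $\Omega$ is connected, $G$ contains $L^2(B)$ for every ball $B$. Thus $G=H^{-1}$.

### 8.3. Finitely many localized profiles on the torus

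Let $\Omega=\mathbb T^d$ and let $\omega$ be open. Take concentric balls $B_*\Subset B^*\Subset\omega$, with Euclidean coordinates on $B^*$. Let $0\le\chi\in C_c^\infty(B^*)$ equal $1$ on $\bar B_*$. Let $\beta$ be smooth, positive in $B_*$ and zero elsewhere. With $\mathcal P_n$ the polynomials of degree at most $n$, put
$$\mathcal U=\mathscr H=\chi\mathcal P_3+\Delta(\beta\mathcal P_2).$$
We show again that $G=H^{-1}$.

*Step 1: the cubic rule.* This step is the Agrachev–Sarychev mechanism [AS], in the form used in [Ne, HMT]. Let $\varphi\in G\cap C^\infty$ and let $v$ be smooth. On $0\le t\le\lambda^{-3}$, the function
$$\tilde u=v+\lambda\varphi+\lambda^3t\,\Delta(\varphi^3)$$
solves the free equation up to an error of mass zero and size $O(\lambda^2)$. By (2.3), the free solution from $u_0+\lambda\varphi$ stays within $C\|u_0-v\|+O(1/\lambda)$ of $\tilde u$, if $u_0$ and $v$ have the same mass. Adding $\lambda\varphi$, waiting, and subtracting $\lambda\varphi$ shows that $\Delta(\varphi^3)\in G$. By polarization,
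$$\Delta(\varphi_1\varphi_2\varphi_3)\in G\qquad\text{for }\varphi_i\in G\cap C^\infty. \tag{8.2}$$

*Step 2: $\Delta C_c^\infty(B_*)\subset G$.* Suppose that $\Delta(\beta\mathcal P_n)\subset G$, which holds for $n=2$. For $\psi\in\beta\mathcal P_{n-2}$ and $p\in\mathcal P_3$,
$$2p\psi=(\chi p)\big[\chi\,\Delta(x_1^2\psi)-2(\chi x_1)\Delta(x_1\psi)+(\chi x_1^2)\Delta\psi\big].$$
By (8.2), $\Delta(p\psi)\in G$. So $\Delta(\beta\mathcal P_{n+1})\subset G$. For $\varphi\in C_c^\infty(B_*)$, approximating $\varphi/\beta$ by polynomials in $C^1(\bar B_*)$ now shows that $\Delta\varphi\in G$.

*Step 3: propagation.* Let $\mathcal O$ be the largest open set with $\Delta C_c^\infty(\mathcal O)\subset G$. It exists by a partition of unity, and it is nonempty by Step 2. We show that every ball $B\subset\mathcal O$ has $\bar B\subset\mathcal O$.

Given a point of $\partial B$, take a ball $B_\rho(x_0)\subset B$ tangent to $\partial B$ there. Put $R=\Lambda\rho$, with $\rho$ so small that $B_R(x_0)$ is a ball and $B\not\subset\bar B_R(x_0)$. For $r\le R$, the source that melts $B_r(x_0)$ in Lemma 6.2(ii) is an $\mathcal X$-limit of elements of $\Delta C_c^\infty(B_{r/\Lambda}(x_0))$. These are available. Hence $u\leadsto P_ru$.

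Let $z$ annihilate $E$. By (8.1), every $z_r$ is harmonic in $B$. So $z_r-z_R$ is harmonic in the connected set $B\cup B_r$. It vanishes on the nonempty open set $B\setminus\bar B_R$, hence also on $B_r$. Taking traces, $z=z_R$ on $\partial B_r$ for every $r\le R$. Therefore $z$ is harmonic in $B_R$.

Thus $E\supset\Delta H_0^1(B_R)$, and Lemma 8.1 gives $B_R(x_0)\subset\mathcal O$. This ball contains the given point of $\partial B$, so $\bar B\subset\mathcal O$.

If $\mathcal O\ne\mathbb T^d$, some ball in $\mathcal O$ touches $\partial\mathcal O$, which is now impossible. So $G$ contains all smooth functions of mass zero, as well as $\chi$. Hence $G=H^{-1}$.

### 8.4. Conclusion

We may assume that $u_1$ is a finite sum of eigenfunctions of $\Delta$. Choose $t_0\in(0,T/3)$ with $\|S_{t_0}u_1-u_1\|_X<\varepsilon$. By smoothing, $S_{t_0}$ maps an $H^{-1}$-neighbourhood $\mathcal W$ of $u_1$ into the $\varepsilon$-ball of $X$ about $u_1$.

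In cases (a) and (c) we have shown that $0\leadsto u_1$. So one control, of duration $t_1<T/3$, maps a neighbourhood $\mathcal W_0$ of $0$ into $\mathcal W$. In case (b), take $t_1=0$ and $\mathcal W_0=\mathcal W$.

Proposition 5.3 sends all data of mass $m_0$ into $\mathcal W_0$ at time $T-t_0-t_1$. In case (a) we apply it to the indicator of a compact subset of $\omega$ of positive measure, in case (b) to the prescribed $\zeta$, and in case (c) to $\chi$. Concatenating the three stages proves Theorem 2. ∎

## 9. Proof of Theorem 1

By Theorem 2(a), one control makes $z=u-\bar u$ as small as we wish in $H^1$ at time $T/2$, for all $u_0$ of a given mass. It remains to prove a local result. For $\bar u=0$ on the torus this is in [HMT]. For the general case we combine known methods [AEWZ, EMZ, FT, Ma].

On $[T/2,T]$ the function $\bar u$ is smooth. With $c=3\bar u^2-1$,
$$z_t+\Delta^2z-\Delta(cz)=f+\Delta(3\bar uz^2+z^3). \tag{9.1}$$
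After time reversal, the adjoint of the linear part is $\varphi_t+\Delta^2\varphi=c\Delta\varphi$. Its solutions satisfy $\|\varphi(t')\|_2\le C\|\varphi(t)\|_2$ for $t\le t'$.

*Step 1: an interpolation inequality.* We show that there is $\theta\in(0,1)$ such that, for $0<l\le1$,
$$\|\varphi(t+l)\|_2\le e^{C/l}\|\varphi(t+l)\|_{L^1(\omega)}^\theta\|\varphi(t)\|_2^{1-\theta}. \tag{9.2}$$

Suppose first that $c$ is constant. By [BM, Theorem 1], any sum $\psi$ of Neumann eigenfunctions of $-\Delta$ with eigenvalues at most $\lambda$ satisfies $\|\psi\|_\infty\le Ce^{C\sqrt\lambda}\|\psi\|_{L^1(\omega)}$. Splitting into low and high frequencies gives
$$\|\varphi(t+l)\|_2\le Ce^{C\sqrt\lambda}\big(\|\varphi(t+l)\|_{L^1(\omega)}+e^{-\lambda l}\|\varphi(t)\|_2\big).$$
Using $C\sqrt\lambda\le\lambda l/2+C'/l$ and optimizing in $\lambda$ gives (9.2) with $\theta=1/2$.

Now let $\Omega=\mathbb T^d$. The Foias–Temam energy estimate for $\Psi=e^{(t-t_0)|D|}\bar u$ reads $\frac d{dt}\|\Psi\|_{H^2}^2\le C(1+\|\Psi\|_{H^2}^6)$. Since $\bar u$ is bounded in $H^2$ on $[T/4,T]$, there is $\rho>0$ with $\sum_ke^{\rho|k|}|\hat c(t,k)|\le C$ on $[T/2,T]$.

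For $0\le r\le l$ put $\Phi(r)=e^{\rho r|D|/l}\varphi(t+r)$. Then
$$\frac d{dr}\|\Phi\|_2^2\le\sup_k\Big(\frac{2\rho|k|}l-|k|^4+C\Big)\|\Phi\|_2^2\le Cl^{-4/3}\|\Phi\|_2^2 .$$
So $\|e^{\rho|D|}\varphi(t+l)\|_2\le e^{C/l}\|\varphi(t)\|_2$.

We now use Vessella's propagation of smallness, as stated in [AEWZ, Theorem 4]. If $|\partial^\alpha\psi|\le M|\alpha|!\,\rho_1^{-|\alpha|}$ on $B_{2R}\subset\mathbb R^d$ and $\omega\subset B_R$ has positive measure, then
$$\|\psi\|_{L^\infty(B_R)}\le C\|\psi\|_{L^1(\omega)}^\theta M^{1-\theta},$$
with $C$ and $\theta$ independent of $\psi$ and $M$. Applied to the periodic extension of $\varphi(t+l)$, with $B_R$ containing a period cell, this gives (9.2).

*Step 2: the cost of linear null controls.* Let $t_2=t_1+l$. Apply (9.2) between $t_1$ and each time in $[t_1+l/2,t_2]$, use Young's inequality, and average. For some $K>0$,
$$e^{-K/l}\|\varphi(t_2)\|_2-e^{-(K+1)/l}\|\varphi(t_1)\|_2\le\int_{t_1}^{t_2}\|\varphi\|_{L^1(\omega)} .$$
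Partition $(t,t+\ell]$ into intervals accumulating at $t$, with lengths in geometric progression of ratio $K/(K+1)$. The sum telescopes, and for $\ell\le1$ we get
$$\|\varphi(t+\ell)\|_2\le e^{C/\ell}\int_t^{t+\ell}\|\varphi\|_{L^1(\omega)}.$$
By duality, on any subinterval of length $\ell\le1$, the linear part of (9.1) has a null control supported in $\omega$ with $\|f\|_\infty\le e^{C/\ell}\|z_0\|_2$.

*Step 3: iteration.* Let $Y=C_tH^1\cap L^2_tH^3$. The linear equation is well posed in $Y$ for sources in $L^2H^{-1}$. For $d\le3$,
$$\|3\bar uz^2+z^3\|_{L^2H^1}\le C(\|z\|_Y^2+\|z\|_Y^3).$$
Use the linear null control in the nonlinear equation. A continuity argument gives $C_1\geq C$ such that, whenever $e^{C_1/\ell}\|z_0\|_{H^1}\le1$, the state at the end of the interval has $H^1$ norm at most $e^{C_1/\ell}\|z_0\|_{H^1}^2$.

Repeat this on consecutive intervals of lengths $\ell_k=\ell_0(2/3)^k$, where $\ell_0=\min(1,T/6)$. Let $z_k$ be the state at the start of the $k$-th interval. If $\|z_k\|_{H^1}\le e^{-2C_1/\ell_k}$, then
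$$\|z_{k+1}\|_{H^1}\le e^{-3C_1/\ell_k}=e^{-2C_1/\ell_{k+1}} .$$
Theorem 2(a) provides the case $k=0$. The controls on these intervals are bounded by $1$, and $z$ vanishes at time $T/2+3\ell_0\le T$. Setting $f=0$ afterwards proves Theorem 1. ∎

## 10. Proof of Theorem 3

Repeat §§2–8 with $A(u)=u^3$, $\mathcal V=L^4_{t,x}$ and $\zeta_\tau=\zeta$, and without the term $-u$. Every term containing a gradient of a state, of $g$ or of $v$ came from the term $-\Delta u$ in $A$. These terms disappear from both sides of the estimates, and (3.1) is not needed. In (6.3) only the last term remains, so only the $L^4$ bound on $\nabla Z^-$ is needed there.

The $H^1$ regularity of states was used in two further places.

- In Proposition 7.1 it provided compactness in $H^{-1}$. Define $\mathcal F$ in $L^4$ instead, take $N(v)=1+\|v\|_4^4$, and use the compact embedding $L^4\subset H^{-1}$.
- In §8.4 it improved the final norm. For $X=H^{-1}$, take $t_0=0$.

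The bound on free solutions used in Proposition 5.3 still follows from $\frac d{dt}\|w\|^2+c\|w\|^4\le C$. The rest of the proof is unchanged. ∎
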